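\documentclass[10pt]{amsart}

\usepackage{amsmath, amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\cc}{\mathfrak{c}}
\newcommand{\ZFC}{\textsf{ZFC}}
\newcommand{\ZF}{\textsf{ZF}}
\newcommand{\PFA}{\textsf{PFA}}
\newcommand{\SPFA}{\textsf{SPFA}}
\newcommand{\MM}{\textsf{MM}}
\newcommand{\FA}{\textsf{FA}}
\newcommand{\Th}{\mathrm{Th}}
\newcommand{\last}{\mathrm{last}}
\renewcommand{\restriction}{\mathord{\upharpoonright}}

\title{On the consistency strength of $\textsf{PFA}(\mathfrak{c})$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Proper Forcing Axiom for partial orders of size at most the continuum is equiconsistent with the existence of a $\Sigma^2_1$-indescribable cardinal.
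\end{abstract}

\maketitle

\section{Introduction}

Large cardinals provide the scale on which extensions of $\ZFC$ are compared, and the strong forcing axioms are among the most prominent extensions whose place on that scale is unknown. For a class $\Gamma$ of partial orders, $\FA(\Gamma,\omega_1)$ says that any $\omega_1$ many dense subsets of a poset in $\Gamma$ are met by a single filter. Taking $\Gamma$ to consist of the proper, the semiproper, or the stationary set preserving posets gives, respectively, the Proper Forcing Axiom ($\PFA$), the Semiproper Forcing Axiom ($\SPFA$), and Martin's Maximum ($\MM$). All three are consistent relative to a supercompact cardinal (see \cite{FMS} and \cite{Sh}). The conjecture that this is optimal lies beyond current inner model theory, so it is natural to divide the axioms into fragments and to measure these one at a time.

The most direct division is by size. Write $\PFA(\chi)$, $\SPFA(\chi)$ and $\MM(\chi)$ for the restrictions to posets of cardinality at most $\chi$, and let $\cc=2^\omega$. The axiom $\PFA(\omega_1)$ needs no large cardinals, and Dobrinen, Krueger, Marun, Mota and Zapletal \cite{DKMMZ} proved the same for $\MM(\omega_1)$. On the other hand, $\PFA(\cc^+)$ already implies Projective Determinacy, by work of Schimmerling \cite{Sc}. Between them lies $\PFA(\cc)$, which suffices for many of the classical applications of $\PFA$. By arguments of Todor\v{c}evi\'c it implies the failure of $\square(\omega_2)$, and hence that $\omega_2$ is weakly compact in $L$ (see \cite{To84} and \cite{To87}).

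The known upper bound for $\PFA(\cc)$ is considerably higher. Following \cite{Ne}, call $\langle Q,\psi\rangle$ a \emph{$\Sigma^2_1$ truth} for a cardinal $\kappa$ if $Q\subset H(\kappa)$, $\psi$ is a first order formula, and $(H(\kappa^+),\in,B)\models\psi[Q]$ for some $B\subset H(\kappa^+)$. The cardinal $\kappa$ is \emph{$\Sigma^2_1$-indescribable} if for each such pair there is a cardinal $\alpha<\kappa$ for which $\langle Q\cap H(\alpha),\psi\rangle$ is a $\Sigma^2_1$ truth. A poset is \emph{$\cc$-linked} if it is the union of $\cc$ many sets of pairwise compatible conditions. Neeman and Schimmerling \cite{NS} proved that $\SPFA$ for $\cc$-linked posets is consistent relative to a $\Sigma^2_1$-indescribable cardinal, and Neeman \cite{Ne} proved that $\PFA$ for $\cc$-linked posets requires such a cardinal in $L$. Since a $\cc$-linked poset can have more than $\cc$ elements, Neeman's theorem does not apply to $\PFA(\cc)$. To our knowledge, the best lower bound for $\PFA(\cc)$ has remained a weakly compact cardinal, which leaves a gap containing the $\Pi^1_n$-indescribable cardinals for all $n>1$. Our main theorem closes this gap.

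\begin{theorem}\label{main}
Let $\Gamma_0$ be the class of proper, countably distributive posets of cardinality at most $(\omega_2)^\omega$, and assume $\FA(\Gamma_0,\omega_1)$. Then:
\begin{enumerate}
\item $\omega_2$ is inaccessible in $L$;
\item $\omega_2$ is $\Sigma^2_1$-indescribable in $L$.
\end{enumerate}
Consequently, each of $\PFA(\cc)$ and $\SPFA(\cc)$ is equiconsistent over $\ZFC$ with the existence of a $\Sigma^2_1$-indescribable cardinal.
\end{theorem}

For the last sentence, note that $\PFA(\cc)$ implies $\cc\ge\omega_2$, so that $(\omega_2)^\omega=\cc$ and $\FA(\Gamma_0,\omega_1)$ holds. Conversely, posets of size at most $\cc$ are $\cc$-linked, so the model of \cite{NS} satisfies $\SPFA(\cc)$ and $\PFA(\cc)$.

The idea of the proof comes from \cite{DKMMZ}. There, a stationary subset of $[H(\omega_2)]^\omega$ is made visible at $\omega_1$ without collapsing $H(\omega_2)$. A countable transitive model is attached to each point of a club, the attached models obey a continuity requirement, and stationarily often they are exactly the transitive collapses of the relevant elementary submodels. We face the same difficulty one cardinal higher, since a poset of size $\omega_2$ cannot collapse the structure on which a $\Sigma^2_1$ truth for $\omega_2$ is witnessed. So we attach a transitive set to each countable elementary submodel of $L_{\omega_2}$, and compare it with the collapses of the larger models which have that trace. Wherever the attached set fails to see the given truth, it is too large to be such a collapse. A poset of size $\cc$ can record this by making continuity \emph{fail} there. A well-foundedness argument then shows that, at one of any infinitely many reflection points, the attached set is exactly right. No fine structure is used.

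\section{Short Models and Tight Models}

This section introduces the attached sets and proves, in $\ZFC$, the two facts about them on which the main theorem rests. Throughout the paper $\kappa=\omega_2$ and $\lambda=(\kappa^+)^L$. Cardinals without a superscript are computed in $V$. Fix a regular cardinal $\theta>2^{2^{\kappa}}$. By a \emph{model} we mean a countable elementary submodel of $(H(\theta),\in)$. For a model $M$, let $\pi_M$ be the inverse of its transitive collapse and let $\theta_M$ be the order type of $M\cap\theta$. Thus $\pi_M$ restricts to an elementary embedding of $L_{\theta_M}$ into $L_\theta$ with range $M\cap L$.

Let $\ZF^-$ be $\ZF$ without Power Set, formulated with Collection. We use two standard facts about $L$ (see Chapter 13 of \cite{Je}).

\begin{enumerate}
\item[(L1)] There is a sentence whose transitive models are exactly the sets $L_\eta$ for limit $\eta$. The map $\xi\mapsto L_\xi$ and the well-ordering $<_L$ are uniformly definable over these sets. In particular, their elementary submodels collapse to sets of the same form.
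\item[(L2)] Suppose that $L_\eta\models\ZF^-$, $\omega\le\rho<\eta$, and $Z\in L_\eta$ is a subset of $L_\rho$. Then $Z\in L_\zeta$ for some $\zeta<\eta$ such that $L_\eta\models|\zeta|=|\rho|$.
\end{enumerate}

The following sets are similar to those in Jensen's proof that $\diamondsuit^+$ holds in $L$ (see \cite{De}).

\begin{definition}
Let $\mu$ be a countably infinite ordinal. A \emph{$\mu$-level} is a set $L_\eta$, with $\mu<\eta<\omega_1$, which satisfies $\ZF^-$ and in which $\mu$ is a cardinal.
\begin{enumerate}
\item $K(\mu)$ is the union of all $\mu$-levels;
\item $\nu(\mu)$ is the supremum of the order types of the well-orderings of $\mu$ which belong to $K(\mu)$;
\item $\mathcal Z(\mu)=\{Z\in K(\mu)\colon Z\subset L_{\nu(\mu)}\}$.
\end{enumerate}
\end{definition}

Suppose that $M$ is a model and $\alpha\in M$ is an uncountable ordinal which is a cardinal of $L$, with $\alpha\le\kappa$. Put
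$$\mu=\pi_M^{-1}(\alpha)\quad\text{and}\quad\nu=\pi_M^{-1}\big((\alpha^+)^L\big).$$
Then $L_{\theta_M}$ is a $\mu$-level in which $\nu$ is the cardinal successor of $\mu$. So $L_{\theta_M}\subset K(\mu)$ and $\nu\le\nu(\mu)$.

\begin{definition}
With this notation, $M$ is \emph{short at $\alpha$} if $\nu<\nu(\mu)$, and $M$ is \emph{tight at $\alpha$} if $\mathcal Z(\mu)\subset L_{\theta_M}$.
\end{definition}

A well-ordering of $\mu$ is a subset of $L_\mu$, and those in $L_{\theta_M}$ have order type less than $\nu$. Hence, if $M$ is tight at $\alpha$, then $\nu(\mu)=\nu$. Tightness is our counterpart of the reflection clause of \cite{DKMMZ}: it says that $\mathcal Z(\mu)$, which depends only on $\mu$, is exactly the power set of $L_\nu$ as computed in $L_{\theta_M}$.

\begin{definition}
Let $M$ be a model and $X\in M$. We say that $g$ \emph{escapes $M$ on $X$} if $g$ is a function from $M\cap X$ to $M\cap X$ and, for every function $s\in M$ assigning a countable subset of $X$ to each element of $X$, there is some $a\in M\cap X$ with $g(a)\notin s(a)$.
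\end{definition}

Note that such a $g$ is not the restriction of a function $f\colon X\to X$ in $M$, as one sees by letting $s(a)=\{f(a)\}$.

The first lemma produces tight models in an arbitrary universe. The observation behind it, that larger cardinals of a collapsed hull are collapsed no later than smaller ones, is familiar from the proof of Jensen's covering lemma.

\begin{lemma}\label{tight}
Let $\langle\alpha_n\colon n<\omega\rangle$ be a sequence of cardinals of $L$ in the interval $[\omega_1,\kappa)$ such that $(\alpha_n^+)^L<\alpha_{n+1}$ for all $n$. If $M$ is a model containing every $\alpha_n$, then $M$ is tight at some $\alpha_n$.
\end{lemma}

\begin{proof}
Suppose not. Let $\mu_n$ and $\nu_n$ be the preimages under $\pi_M$ of $\alpha_n$ and $(\alpha_n^+)^L$. For each $n$ there is a set $Z_n\subset L_{\nu_n}$ in $K(\mu_n)\setminus L_{\theta_M}$. Indeed, if $\nu(\mu_n)=\nu_n$, this is just the failure of tightness. Otherwise, take for $Z_n$ a well-ordering of $\mu_n$ in $K(\mu_n)$ of order type at least $\nu_n$.

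Let $L_{\eta_n}$ be a $\mu_n$-level containing $Z_n$, so that $\eta_n>\theta_M$. By (L2), $Z_n\in L_\zeta$ for some $\zeta$ which has the same cardinality as $\nu_n$ in $L_{\eta_n}$. Since $Z_n\notin L_{\theta_M}$, we have
$$\nu_n<\mu_{n+1}<\theta_M<\zeta.$$
So $\mu_{n+1}$ is not a cardinal in $L_{\eta_n}$. It is a cardinal in $L_{\eta_{n+1}}$, and therefore $\eta_{n+1}<\eta_n$. This holds for all $n$, which is impossible.
\end{proof}

The second lemma turns shortness into a property of a single function on $M\cap L_\kappa$. This is what will allow the forcing to be small.

\begin{lemma}\label{short}
Assume that $\lambda=\kappa^+$. Let $M$ be a model which is short at $\kappa$, and let $\mu=\pi_M^{-1}(\kappa)$. Then there is a function $\bar g\colon L_\mu\to L_\mu$ in $K(\mu)$ such that $\pi_M\circ\bar g\circ\pi_M^{-1}$ escapes $M$ on $L_\kappa$.
\end{lemma}

\begin{proof}
Write $\pi=\pi_M$ and $\nu=\pi^{-1}(\lambda)$. Fix a $\mu$-level $L_\eta$ containing a well-ordering of $\mu$ of order type at least $\nu$. Then $\eta>\theta_M$, and $L_\nu$ has cardinality $\mu$ in $L_\eta$. So $L_\eta$ contains an enumeration $\langle f_i\colon i<\mu\rangle$ of the functions from $\mu$ to $\mu$ which belong to $L_\nu$. By (L2), these are all such functions in $L_{\theta_M}$. Define $\bar g(\langle i,\xi\rangle)=f_i(\xi)$ for $i,\xi<\mu$, and let $\bar g$ take the value $\emptyset$ on the rest of $L_\mu$. Then $\bar g\in L_\eta$. Put $g=\pi\circ\bar g\circ\pi^{-1}$.

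Suppose that $g$ does not escape $M$. Fix a function $s\in M$ on $L_\kappa$, with countable values, such that $g(a)\in s(a)$ for all $a\in M\cap L_\kappa$. Consider any $f\colon\kappa\to\kappa$ in $M\cap L$. Choose $j<\mu$ with $\pi^{-1}(f)=f_j$, and let $i=\pi(j)$. For all $\xi\in M\cap\kappa$,
$$f(\xi)=g(\langle i,\xi\rangle)\in s(\langle i,\xi\rangle).$$
By the elementarity of $M$, $f(\xi)\in s(\langle i,\xi\rangle)$ for all $\xi<\kappa$. By elementarity again, for \emph{every} $f\colon\kappa\to\kappa$ in $L$ there is some $i_f<\kappa$ such that $f(\xi)\in s(\langle i_f,\xi\rangle)$ for all $\xi<\kappa$.

As $\kappa$ is regular in $L$, there is in $L$ a family of $\lambda$ many functions from $\kappa$ to $\kappa$, any two of which agree only on a bounded set. Since $\lambda=\kappa^+$, we can choose $\omega_1$ many of them for which $i_f$ has the same value $i$. Since $\kappa=\omega_2$, there is some $\xi<\kappa$ at which the chosen functions take pairwise distinct values. All these values lie in the countable set $s(\langle i,\xi\rangle)$, a contradiction.
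\end{proof}

\section{Proving the Lower Bound}

The forcing axiom enters the argument only through the next theorem, which says that the existence of escaping functions reflects from $\omega_2$ to $\omega_1$. Given a collection $S$ of countable sets, a collection $\mathcal G$ of functions, and a set $X\in H(\omega_3)$, consider the following statement.

\smallskip
\begin{enumerate}
\item[$(*)_X$] For club many models $M$, if $M\cap X\in S$, then some $g\in\mathcal G$ escapes $M$ on $X$.
\end{enumerate}

\begin{theorem}\label{reflect}
Assume $\FA(\Gamma_0,\omega_1)$. Let $X\in H(\omega_3)$ have cardinality $\omega_2$, and let $\mathfrak A$ be a structure on $X$ in a countable language. Suppose that $S$ and $\mathcal G$ satisfy $(*)_X$. Then every subset of $X$ of cardinality $\omega_1$ is contained in some $Y\prec\mathfrak A$ of cardinality $\omega_1$ such that $S$ and $\mathcal G$ satisfy $(*)_Y$.
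\end{theorem}

In the applications, $X$ will be $L_\gamma$ for some $\gamma\ge\kappa$. Fix a function $F$ such that for $0<\beta<\kappa$, the map $i\mapsto F(\beta,i)$ sends $\omega_1$ onto $L_\beta$. If $Y\prec(L_\gamma,\in,F)$ has cardinality $\omega_1$ and $\omega_1\subset Y$, then $\alpha=Y\cap\kappa$ is an ordinal less than $\kappa$ and $Y\cap L_\kappa=L_\alpha$.

We will also need the following consequence of Theorem \ref{reflect}. It is a variant of the lower bound arguments of Todor\v{c}evi\'c \cite{To84} and of Goldstern and Shelah \cite{GS}, and it handles the case in which $L$ computes $\kappa^+$ incorrectly.

\begin{proposition}\label{pione}
Assume $\FA(\Gamma_0,\omega_1)$. Let $\gamma$ be a limit ordinal with $\kappa<\gamma<\kappa^+$, let $a\in L_\gamma$, and let $\varphi(v)$ be a $\Sigma_1$ formula such that $L\models\neg\varphi(a)$. Then for every $\xi<\kappa$ there is some $Y\prec L_\gamma$ containing $a$ and $\kappa$ such that:
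\begin{enumerate}
\item $Y\cap L_\kappa=L_\alpha$ for some $\alpha$ with $\xi<\alpha<\kappa$;
\item $L\models\neg\varphi(\bar a)$, where $\bar a$ is the image of $a$ under the transitive collapse of $Y$.
\end{enumerate}
\end{proposition}

Granting these two results, we can prove the main theorem.

\begin{proof}[Proof of Theorem \ref{main}]
For (1), apply Proposition \ref{pione} with $\gamma=\kappa+\omega$, $a=\kappa$, and $\varphi(v)$ the formula saying that some element of $v$ maps onto $v$. Then $\bar a=\alpha$, so the cardinals of $L$ are unbounded in $\kappa$. As $\kappa$ is regular and $L$ satisfies \textsf{GCH}, $\kappa$ is inaccessible in $L$.

For (2), let $\langle Q,\psi\rangle$ be a $\Sigma^2_1$ truth for $\kappa$ in $L$. Thus $Q\subset L_\kappa$ is in $L$, and we can fix $B\subset L_\lambda$ in $L$ such that $(L_\lambda,\in,B)\models\psi[Q]$. Call $\alpha<\kappa$ \emph{good} if, in $L$, $\alpha$ is an infinite cardinal for which $\langle Q\cap L_\alpha,\psi\rangle$ is a $\Sigma^2_1$ truth. We must find a good ordinal.

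\smallskip
\emph{Case 1: $\lambda<\kappa^+$.} Then $(\lambda^+)^L\le\kappa^+$, so there is a limit ordinal $\gamma<\kappa^+$ such that $a=\langle\kappa,\lambda,Q,B\rangle$ belongs to $L_\gamma$. Apply Proposition \ref{pione} to $a$, with $\varphi(v)$ saying that one of the first two entries of $v$ is not a cardinal. The collapse of $a$ has the form $\langle\alpha,\bar\lambda,Q\cap L_\alpha,\bar B\rangle$, where $\alpha$ and $\bar\lambda$ are cardinals of $L$ and $\bar B\in L$. By elementarity, $\alpha$ maps onto every nonzero ordinal below $\bar\lambda$ in the collapse of $Y$, so $\bar\lambda=(\alpha^+)^L$. Also by elementarity, $(L_{\bar\lambda},\in,\bar B)\models\psi[Q\cap L_\alpha]$. Hence $\alpha$ is good.

\smallskip
\emph{Case 2: $\lambda=\kappa^+$.} For countable $x\prec L_\kappa$, let $\pi_x\colon L_{\mu_x}\to x$ be the inverse of the transitive collapse and let $Q_x=\pi_x^{-1}[Q\cap x]$. Say that $x$ is \emph{confirmed} if $Q_x\in L_{\nu(\mu_x)}$ and there is some $B'\in\mathcal Z(\mu_x)$ such that
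$$(L_{\nu(\mu_x)},\in,B')\models\psi[Q_x].$$
Let $S$ be the set of countable $x\prec L_\kappa$ which are not confirmed. Let $\mathcal G$ be the set of all functions $\pi_x\circ\bar g\circ\pi_x^{-1}$, where $x\in S$ and $\bar g\colon L_{\mu_x}\to L_{\mu_x}$ belongs to $K(\mu_x)$.

These definitions depend on $x$ alone, and they interact with models as follows. Suppose that $L_\alpha\prec L_\kappa$, where $\alpha\le\kappa$, and that $M$ is a model containing $\alpha$ and $Q$. Then $x=M\cap L_\alpha$ is an elementary submodel of $L_\kappa$, and
$$\mu_x=\pi_M^{-1}(\alpha),\qquad \pi_x=\pi_M\restriction L_{\mu_x},\qquad Q_x=\pi_M^{-1}(Q\cap L_\alpha).$$

\begin{claim}
$S$ and $\mathcal G$ satisfy $(*)_{L_\kappa}$.
\end{claim}

\begin{proof}
Let $M$ be a model containing $Q$ and $B$, and suppose that $x=M\cap L_\kappa$ is in $S$. If $M$ were not short at $\kappa$, then $\nu(\mu_x)=\pi_M^{-1}(\lambda)$, and $\pi_M^{-1}(B)$ would be a member of $\mathcal Z(\mu_x)$ witnessing that $x$ is confirmed. So $M$ is short at $\kappa$, and Lemma \ref{short} gives a member of $\mathcal G$ which escapes $M$ on $L_\kappa$.
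\end{proof}

Let $\mathfrak A$ be the expansion of $(L_\kappa,\in,F)$ by the function sending each $\beta<\kappa$ to the least cardinal of $L$ above $\beta$. By (1), this function maps $\kappa$ into $\kappa$. Apply Theorem \ref{reflect} repeatedly, each time to a set containing $\omega_1$ as a subset and the ordinal obtained at the previous step as an element. We get ordinals $\omega_1\le\alpha_0<\alpha_1<\cdots<\kappa$ such that $L_{\alpha_n}\prec\mathfrak A$ and $(*)_{L_{\alpha_n}}$ holds for every $n$. Each $\alpha_n$ is a limit cardinal of $L$, so $(\alpha_n^+)^L<\alpha_{n+1}$.

Choose a model $N$ which contains $Q$ and every $\alpha_n$, and which lies in each of the countably many clubs given by the statements $(*)_{L_{\alpha_n}}$. By Lemma \ref{tight}, $N$ is tight at $\alpha=\alpha_n$ for some $n$. Let $x=N\cap L_\alpha$.

\begin{claim}
$x$ is confirmed.
\end{claim}

\begin{proof}
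Otherwise $x\in S$, so some $g\in\mathcal G$ escapes $N$ on $L_\alpha$. The domain of $g$ is $x$, so $g=\pi_x\circ\bar g\circ\pi_x^{-1}$ for some $\bar g\colon L_{\mu_x}\to L_{\mu_x}$ in $K(\mu_x)$. As $\bar g\subset L_{\mu_x}$, we have $\bar g\in\mathcal Z(\mu_x)$, and so $\bar g\in L_{\theta_N}$ by tightness. But then $\pi_N(\bar g)$ is a function from $L_\alpha$ to $L_\alpha$ in $N$ whose restriction to $x$ is $g$. This contradicts the fact that $g$ escapes $N$.
\end{proof}

Let $B'\in\mathcal Z(\mu_x)$ witness the claim. By tightness, $B'\in L_{\theta_N}$ and $\pi_N(\nu(\mu_x))=(\alpha^+)^L$. Applying $\pi_N$, we see that $\pi_N(B')\in L$ and
$$\big(L_{(\alpha^+)^L},\in,\pi_N(B')\big)\models\psi[Q\cap L_\alpha].$$
Hence $\alpha$ is good.
\end{proof}

It remains to establish Proposition \ref{pione} and Theorem \ref{reflect}. We begin by deducing the former from the latter.

\begin{proof}[Proof of Proposition \ref{pione}]
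For any $y\prec L_\gamma$ with $a\in y$, countable or not, let $c_y\colon y\to L_{\gamma_y}$ be the transitive collapse. Call $y$ \emph{bad} if $L\models\varphi(c_y(a))$. In that case, let $\zeta_y$ be the least limit ordinal $\zeta>\gamma_y$ such that $L_\zeta\models\varphi(c_y(a))$. Let $\Th(y)$ be the complete theory of $(L_{\zeta_y},\in)$ expanded by a constant $\dot X$, interpreted as $L_{\gamma_y}$, and by a constant $\dot b$ for each $b\in y$, interpreted as $c_y(b)$.

Enumerate the formulas of set theory in three free variables as $\chi_n(w,u,v)$, for $n<\omega$. In any $L_\zeta$ with $\zeta$ a limit, let $t_n(u,v)$ be the $<_L$-least $w$ satisfying $\chi_n(w,u,v)$, or $\emptyset$ if there is none. For bad $y$, define $g_y\colon y\to y$ by letting $g_y(\langle n,b\rangle)=b'$ if $b'\in y$ and the sentence $t_n(\dot b,\dot X)=\dot b'$ is in $\Th(y)$. In all other cases $g_y$ takes the value $\emptyset$.

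\begin{claim}\label{down}
Suppose that $z$ is bad, and that $y\prec z$ contains $a$ and is closed under $g_z$. Then $y$ is bad, $\Th(y)\subset\Th(z)$, and $g_y=g_z\restriction y$.
\end{claim}

\begin{proof}
Working in $L_{\zeta_z}$, let
$$H=\{t_n(c_z(b),L_{\gamma_z})\colon n<\omega,\ b\in y\}.$$
Since $y$ is closed under forming ordered pairs and $c_z$ preserves them, $H$ is the Skolem hull of $c_z[y]\cup\{L_{\gamma_z}\}$. So $H\prec L_{\zeta_z}$. Every element of $L_{\gamma_z}$ has the form $c_z(b')$, so the closure of $y$ under $g_z$ gives $H\cap L_{\gamma_z}=c_z[y]$. Therefore the transitive collapse of $H$, which maps onto $L_\zeta$ for some limit $\zeta$, sends $L_{\gamma_z}$ to $L_{\gamma_y}$ and sends $c_z(b)$ to $c_y(b)$ for each $b\in y$.

The theory $\Th(z)$ asserts that $\varphi(\dot a)$ holds, and that it fails in every limit level of $L$ which has $\dot X$ as an element. The same is then true of $L_\zeta$, with the constants interpreted as for $y$. So $y$ is bad, $\zeta=\zeta_y$, and $\Th(y)\subset\Th(z)$. The last assertion follows from this inclusion and the closure of $y$ under $g_z$.
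\end{proof}

\begin{claim}\label{glue}
There is no family $\mathcal D$ of countable bad sets such that every countable subset of $L_\gamma$ is contained in a member of $\mathcal D$, and $\Th(y)\subset\Th(z)$ whenever $y\subset z$ are in $\mathcal D$.
\end{claim}

\begin{proof}
Given such a family, $T=\bigcup_{y\in\mathcal D}\Th(y)$ is a complete consistent theory with definable Skolem functions. Let $\mathfrak M$ be the Skolem hull of the constants in a model of $T$. Any countably many elements of $\mathfrak M$ are values of terms in the language of a single $\Th(y)$. So an infinite $\in$-descending sequence in $\mathfrak M$ would yield one in $L_{\zeta_y}$. Thus $\mathfrak M$ is well-founded, and by (L1) we may identify it with some $L_\zeta$.

If $t$ is a closed term and the sentence $t\in\dot X$ is in $T$, then $t=\dot b$ is in $T$ for some $b\in L_\gamma$, because this holds for each $\Th(y)$. Moreover, $T$ says that $\dot X$ is transitive and contains every $\dot b$, and the atomic sentences of $T$ about the constants $\dot b$ are those true in $L_\gamma$. It follows that each $\dot b$ is interpreted in $L_\zeta$ as $b$ itself. Hence $L_\zeta\models\varphi(a)$. As $\varphi$ is $\Sigma_1$, this contradicts $L\models\neg\varphi(a)$.
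\end{proof}

Let $S$ be the set of countable bad sets and let $\mathcal G=\{g_y\colon y\in S\}$. We check $(*)_{L_\gamma}$. Let $M$ be a model containing $\gamma$, $a$, $S$, and the function $y\mapsto\Th(y)$ on $S$, and suppose that $x=M\cap L_\gamma$ is in $S$. Assume that $g_x$ does not escape $M$, and fix $s\in M$ witnessing this. Let $\mathcal D\in M$ be the club of all countable $y\prec L_\gamma$ such that $a\in y$ and $s(b)\subset y$ for all $b\in y$. Each $y\in\mathcal D\cap M$ is an elementary submodel of $x$ closed under $g_x$. By Claim \ref{down}, it is bad and $\Th(y)\subset\Th(x)$. In particular, $\Th(y)\subset\Th(z)$ whenever $y\subset z$ are in $\mathcal D\cap M$. By the elementarity of $M$, the family $\mathcal D$ contradicts Claim \ref{glue}.

Theorem \ref{reflect} now gives $Y\prec(L_\gamma,\in,F)$ of cardinality $\omega_1$ such that $\omega_1\cup\{a,\kappa,\xi\}\subset Y$ and $(*)_Y$ holds. Then $Y$ satisfies (1), and we need only show that $Y$ is not bad. If it were, choose a model $N$ containing $a$, $Y$ and $g_Y$ in the club given by $(*)_Y$, and let $x=N\cap Y$. Then $x\prec Y$ is closed under $g_Y$, so Claim \ref{down} shows that $x\in S$ and $g_x=g_Y\restriction x$. Since $g_Y\in N$, the function $g_x$ does not escape $N$ on $Y$. But $g_x$ is the only member of $\mathcal G$ with domain $x$, contradicting the choice of $N$.
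\end{proof}

We turn to Theorem \ref{reflect}. Fix $X$, $\mathfrak A$, $S$ and $\mathcal G$ as in its statement.

\begin{definition}\label{seq}
A sequence $\langle x_\xi\colon\xi<\rho\rangle$, where $\rho\le\omega_1$, is an \emph{escape sequence} if:
\begin{enumerate}
\item each $x_\xi$ is a countable elementary submodel of $\mathfrak A$;
\item $x_\xi\subset x_\delta$ for $\xi<\delta<\rho$, and $x_\delta=\bigcup_{\xi<\delta}x_\xi$ for limit $\delta<\rho$;
\item (\emph{discontinuity}) for every limit $\delta<\rho$ with $x_\delta\in S$, there are $g\colon x_\delta\to x_\delta$ in $\mathcal G$ and $\xi_0<\delta$ such that no $x_\xi$ with $\xi_0<\xi<\delta$ is closed under $g$.
\end{enumerate}
\end{definition}

Clause (3) should be compared with the continuity clause of \cite{DKMMZ}, which requires every function of the model attached at $\delta$ to restrict to a tail of the earlier points.

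\begin{proposition}\label{certify}
If $\langle x_\xi\colon\xi<\omega_1\rangle$ is an escape sequence with union $Y$, then $(*)_Y$ holds.
\end{proposition}

\begin{proof}
Let $N$ be a model containing the sequence and let $\delta=N\cap\omega_1$, so that $N\cap Y=x_\delta$. Suppose that $x_\delta\in S$, and fix $g$ and $\xi_0$ as in clause (3). Let $s\in N$ assign a countable subset of $Y$ to each element of $Y$. The set of $\xi<\omega_1$ such that $s(a)\subset x_\xi$ for all $a\in x_\xi$ is a club in $N$, so it has an element $\xi$ with $\xi_0<\xi<\delta$. Choose $a\in x_\xi$ with $g(a)\notin x_\xi$. Then $g(a)\notin s(a)$. Thus $g$ escapes $N$ on $Y$.
\end{proof}

The poset which adds an escape sequence is a version of Moore's poset for the Mapping Reflection Principle \cite{Mo}, and the proof of its properness follows his. Its conditions list only subsets of $X$, with no elementary submodels of $H(\theta)$.

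\begin{definition}
$P$ is the set of all escape sequences of countable successor length, ordered by end-extension. For $p\in P$, $\last(p)$ denotes the last entry of $p$.
\end{definition}

Clearly $|P|\le(\omega_2)^\omega$. Given $p\in P$ and $a\in X$, we obtain a condition by appending to $p$ any countable elementary submodel of $\mathfrak A$ which includes $\last(p)\cup\{a\}$. In particular, the set $D_a=\{p\in P\colon a\in\last(p)\}$ is dense and open.

\begin{proposition}\label{generic}
Let $M$ be a model in the club given by $(*)_X$ which contains $\mathfrak A$ and $P$, and let $p\in P\cap M$. Then there is a condition $q\le p$ which extends a member of $D\cap M$ for every dense open $D\subset P$ in $M$.
\end{proposition}

\begin{proof}
Let $x=M\cap X$, and let $\langle E_n\colon n<\omega\rangle$ list the dense open subsets of $P$ in $M$. If $x\in S$, fix $g\in\mathcal G$ which escapes $M$ on $X$. We construct conditions $p=p_0,p_1,\dots$ in $M$ such that $p_{n+1}\in E_n$ properly extends $p_n$.

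If $x\notin S$, any choice of $p_{n+1}$ will do. Suppose that $x\in S$. For each $a\in X$, choose a condition $q_a\in E_n$ which properly extends $p_n$ and whose first new entry contains $a$. By elementarity, we may take the function $a\mapsto q_a$ to be in $M$. Then the function $a\mapsto\last(q_a)$ is in $M$ as well, so there is some $a\in x$ with $g(a)\notin\last(q_a)$. Let $p_{n+1}=q_a$, which is in $M$. Every entry of $p_{n+1}$ beyond $p_n$ contains $a$ and omits $g(a)$, and hence is not closed under $g$.

The sequence $\bigcup_np_n$ is an escape sequence of some countable limit length $\delta$. Its entries are countable elements of $M$, so they are subsets of $x$. Their union is all of $x$, since $D_a\in M$ for each $a\in x$. Let $q$ be the result of appending $x$. Clauses (1) and (2) of Definition \ref{seq} hold for $q$. If $x\in S$, then $g$ and the last index of $p_0$ witness clause (3) at $\delta$. So $q$ is a condition, and it extends every $p_n$.
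\end{proof}

\begin{corollary}\label{props}
The following hold:
\begin{enumerate}
\item $P\in\Gamma_0$;
\item for every $\xi<\omega_1$, the set of conditions of length greater than $\xi$ is dense.
\end{enumerate}
\end{corollary}

\begin{proof}
The condition $q$ of Proposition \ref{generic} is a master condition for $M$, so $P$ is proper. Given countably many dense open sets, we can choose $M$ to contain each of them, and then $q$ lies in their intersection. So $P$ is countably distributive, which proves (1).

For (2), suppose that $p$ has no extension of length greater than $\xi$. By the density of the sets $D_a$, $p$ forces that $X$ is the union of countably many countable sets. This is impossible, since $X$ is uncountable and $P$ preserves $\omega_1$.
\end{proof}

\begin{corollary}\label{final}
Assume $\FA(\Gamma_0,\omega_1)$, and let $A\subset X$ have cardinality $\omega_1$. Then there is an escape sequence of length $\omega_1$ whose union includes $A$.
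\end{corollary}

\begin{proof}
Take a filter on $P$ which meets $D_a$ for each $a\in A$ and meets each of the dense sets in Corollary \ref{props}(2). Any two of its members are comparable, and its union is the required sequence.
\end{proof}

The union $Y$ of the sequence in Corollary \ref{final} is an elementary submodel of $\mathfrak A$ of cardinality $\omega_1$, and $(*)_Y$ holds by Proposition \ref{certify}. This proves Theorem \ref{reflect}, and with it Theorem \ref{main}.

\section{Final Remarks}

Three questions are suggested by the proof. First, Theorem \ref{main} shows that $\PFA(\cc)$ has the same consistency strength as $\PFA$ for $\cc$-linked posets, but it does so by passing to $L$, and it gives no direct implication.

\begin{question}
Does $\PFA(\cc)$ imply $\PFA$ for $\cc$-linked posets?
\end{question}

Second, the construction in Proposition \ref{generic} gives a master condition for one model at a time, and we do not know whether a better behaved poset could be used.

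\begin{question}
Does the forcing axiom for $\omega$-proper posets of cardinality at most $\cc$ imply that $\omega_2$ is $\Sigma^2_1$-indescribable in $L$?
\end{question}

Finally, Neeman \cite{Ne} also proved that $\PFA$ for $\cc^+$-linked posets, in a proper forcing extension of a fine structural model, requires a $\Sigma^2_1$-indescribable gap $[\kappa,\kappa^+]$ in that model.

\begin{question}
Does $\PFA(\cc^+)$ suffice for the same conclusion?
\end{question}

The proof of Theorem \ref{reflect} works for a set $X$ of any cardinality $\chi\ge\omega_2$, using a poset of size $\chi^\omega$ and a larger $\theta$. What does not carry over directly is Section 2, which depends on the fact that the collapses of countable hulls of $L$ are all levels of a single hierarchy.

\end{document}
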